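\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\scal{\operatorname{scal}}

\begin{document}

\title[Positive scalar curvature on non-obtuse polyhedra]
{Existence of positive scalar curvature on polyhedra with non-obtuse angles.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a compact manifold with corners and embedded facets, of dimension at least $4$. We prove that its combinatorial type can be realized with positive scalar curvature, mean convex facets and non-obtuse dihedral angles if and only if the mod~$2$ cycle formed by its vertices bounds in the clique complex of its facets. This answers a question of Gromov. We also study realizations of a simple polytope by orientable manifolds and by the polytope itself. The metrics are obtained by raising the indices of critical points on the mirrors of a reflection group.
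\end{abstract}

\maketitle

\section{Introduction.}

By the Gauss--Bonnet formula, a positively curved polygon with convex sides and non-obtuse angles has at most three vertices. Scalar curvature restricts combinatorics in higher dimensions too. Call a manifold with corners \emph{positive} if it has a metric of positive scalar curvature for which the facets have nonnegative mean curvature and the dihedral angles are at most $\pi/2$. A simplex is positive. A cube is not, since reflections in its facets would produce positive scalar curvature on a torus. Gromov \cite{gr} asked which combinatorial types are positive. This is the scalar curvature counterpart of the problem which Andreev's theorem solves for hyperbolic $3$-polytopes.

Yu \cite{yu}, building on work with Wu \cite{wy}, answered the question for simple $3$-polytopes: the positive ones are those obtained from a tetrahedron by repeatedly cutting off vertices. He also constructed examples in higher dimensions by equivariant surgery. We know of no earlier characterization in any dimension $n\geq4$.

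Our answer involves two objects. The \emph{clique complex} $L(Q)$ has a simplex for every set of pairwise intersecting facets of $Q$. Every vertex of $Q$ lies in $n$ facets and so gives an $(n-1)$-simplex of $L(Q)$. The sum of these simplices is a cycle $z(Q)$. The remaining terms are explained in Section~\ref{definitions}.

\begin{theorem}
\label{main}
A polyhedron $Q$ of dimension $n\geq4$ has the combinatorial type of a positive polyhedron if and only if $z(Q)$ is zero in $H_{n-1}(L(Q);\ZZ/2)$.
\end{theorem}

A combinatorial type does not prescribe the topology of the faces. Prescribing more of it leads to finer homology theories. For a simple polytope $P$, the boundary of the dual polytope is an $(n-1)$-sphere inside $L(P)$. Denote by $[P]_{ko}$ and $[P]_{KO}$ its classes in the reduced connective and periodic real $K$-homology of $L(P)$.

\begin{theorem}
\label{polytope}
Let $P$ be a simple convex polytope of dimension $n\geq4$.
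\begin{enumerate}
\item $P$ has the combinatorial type of an orientable positive polyhedron if and only if $z(P)$ is zero in $H_{n-1}(L(P);\ZZ)$. That polyhedron can then be chosen to agree with $P$ near the boundary.
\item If $n\geq5$ and $[P]_{ko}=0$, then $P$ itself is positive. If $P$ is positive, then $[P]_{KO}=0$.
\item If $n\geq 5$ and no $n+5$ facets intersect pairwise, then $P$ is positive if and only if $[P]_{ko}=0$.
\end{enumerate}
\end{theorem}

For instance, if $n\geq5$ and some facet of $P$ meets all the others, then $L(P)$ is a cone and $P$ is positive. This covers the duals of all neighborly simplicial polytopes. All the metrics we construct have totally geodesic facets and right angles.

The formulation of one step follows Kogan's paper \cite{k} on semi-free circle actions. His cancellation theorem shows that the index of a fixed critical point is not rigid. It can be exchanged against a free critical orbit, and free orbits can be handled by ordinary Morse theory in the quotient. We use the same exchange for reflections, in the direction which creates an orbit (Theorem~\ref{exchange}). Positive scalar curvature descends through critical points of index at least $3$, and the exchange gives every critical point on a face of codimension $j$ an index of at least $j$. So a bordism may create and destroy faces of codimension $3$ or more at no cost. This is why only pairwise intersections of facets enter the definition of $L(Q)$.

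The functions produced by the exchange are, up to sign, Mayer's special Morse functions \cite{ma}. Similar local modifications appear in \cite{bnr,bl}. Hanke \cite{h} used Mayer's functions to extend the Gromov--Lawson bordism theorem \cite{gl} to oriented equivariant bordisms, and found the condition that strata of codimension two must meet the target manifold. Theorem~\ref{bordism} is the analogue of his result for reflection groups.

Section~\ref{definitions} sets up the notation and states four intermediate theorems. Section~\ref{representatives} finds positive representatives of bordism classes, and Section~\ref{section-exchange} treats the exchange. Section~\ref{obstructions} derives the obstructions from the Davis complex. The last section removes the critical points of a bordism, one codimension at a time, and proves Theorems~\ref{main} and~\ref{polytope}.

We quote classical Morse theory from \cite{m} and its invariant form from \cite{wa}. One other input deserves notice. The ``only if'' parts of Theorems~\ref{main} and~\ref{polytope}(1) use the width theorem of the recent preprint \cite{o}, stated below as Theorem~\ref{width}. None of the existence results depends on it, and neither do parts (2) and (3) of Theorem~\ref{polytope}.

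\section{Definitions and Main Results.}
\label{definitions}

A \emph{polyhedron} is a compact connected smooth $n$-manifold $Q$ with corners and nonempty boundary, in which every corner point of codimension $j$ lies in exactly $j$ facets. The facets $Q_1,\dots,Q_m$ are the closures of the components of the codimension one stratum. For $\sigma\subset\{1,\dots,m\}$ put $Q_\sigma=\bigcap_{v\in\sigma}Q_v$, with $Q_\emptyset=Q$. The \emph{faces} are the components of the sets $Q_\sigma$. Two $n$-dimensional polyhedra have the same \emph{combinatorial type} if their posets of faces are isomorphic.

The complex $L(Q)$ and the mod $2$ chain $z(Q)$ depend only on the combinatorial type. If $Q$ is oriented, we order the facets at each vertex so that their inward normals form a positive basis. This makes $z(Q)$ an integral chain.

Fix a simplicial complex $L$ with vertices $1,\dots,m$. An \emph{$L$-manifold} is a compact manifold $X$ with corners whose facets are labelled by vertices of $L$, so that each corner point of codimension $j$ has $j$ distinct labels and these span a simplex of $L$. We call $j$ the \emph{depth} of the point. Write $X_\sigma$ for the set of points which carry all the labels in $\sigma$. It may be empty or disconnected. An \emph{$L$-bordism} $Z$ from $X^0$ to $X^1$ is defined in the same way, except that $X^0$ and $X^1$ are two further disjoint, unlabelled parts of its boundary. A polyhedron $Q$ is an $L(Q)$-manifold.

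Let $\rho_v\geq0$ be a defining function for $X_v$. The \emph{double} of $X$ is the closed manifold
$$
U(X)=\{(x,y)\in X\times\RR^m \mid y_v^2=\rho_v(x)\text{ for all }v\}.
$$
The group $G=(\ZZ/2)^m$ acts by changing the signs of the $y_v$, with quotient $X$. The double does not depend on the $\rho_v$ up to equivariant diffeomorphism. The double of an $L$-bordism is a $G$-bordism. The chamber $\{y\geq0\}$ is diffeomorphic to $X$, and in any invariant metric its facets are totally geodesic and meet at right angles. This gives one direction of Gromov's reflection principle. The other is used only for the obstructions.

\begin{theorem}[\cite{gr}; see also \cite{yu} and {\cite[Section 4]{hl}}]
\label{reflection}
A polyhedron $Q$ is positive if and only if $U(Q)$ has a $G$-invariant metric of positive scalar curvature.
\end{theorem}

Accordingly, we call an $L$-manifold \emph{positive} if its double has such a metric.

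Consider the cubical cone and its base,
$$
C=\{t\in[0,1]^m\mid \{v\mid t_v<1\}\in L\},\qquad
\partial C=\{t\in C\mid t_v=0\text{ for some }v\}.
$$
The base is homeomorphic to $|L|$ and the apex is $o=(1,\dots,1)$. Choose thin compatible collars of the $X_v$. Take $\rho_v:X\to[0,1]$ equal to the collar coordinate where $\rho_v\leq2/3$, and equal to $1$ outside the collar. This gives a map $\rho:(X,\partial X)\to(C,\partial C)$. If $X$ has a $B$-structure, where $B$ is one of $O$, $SO$, $U$, $Spin$, we obtain a bordism class
$$
[X]\in\Omega^B_n(C,\partial C)\cong\widetilde\Omega^B_{n-1}(L).
$$

For a polyhedron $Q$, the image of $[Q]$ in homology is $z(Q)$. Indeed, $\rho(Q)$ lies in the $n$-skeleton of $C$, and its degree over the $n$-cube $[0,1]^\sigma$, computed near the corner $0$ of that cube, counts the vertices of $Q$ with label set $\sigma$. For spin $Q$ we write $[Q]_{ko}$ and $[Q]_{KO}$ for the images under the Atiyah--Bott--Shapiro orientation. For a polytope this agrees with the earlier notation, since $\rho$ maps $\partial P$ with degree one onto the dual sphere.

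\begin{theorem}
\label{kernel}
Every class in the kernel of one of the maps
$$
\widetilde\Omega^O_{n-1}(L)\to H_{n-1}(L;\ZZ/2),\quad
\widetilde\Omega^U_{n-1}(L)\to H_{n-1}(L;\ZZ),\quad
\widetilde\Omega^{Spin}_{n-1}(L)\to ko_{n-1}(L)
$$
is represented by a positive $L$-manifold.
\end{theorem}

A \emph{Morse function} on an $L$-bordism $Z$ is an invariant Morse function $f:U(Z)\to[0,1]$ with $f^{-1}(i)=U(X^i)$ for $i=0,1$, and with no critical points on the boundary. We regard its critical orbits as points of $Z$. Let $p$ be one, with label set $\sigma$. Near a point over $p$ the invariant Morse lemma gives coordinates in which
\begin{equation}
\label{chart}
f=f(p)+q(x)+\sum_{v\in\sigma}\varepsilon_vy_v^2,\qquad\varepsilon_v=\pm1,
\end{equation}
and the $v$-th generator of $G$ changes only the sign of $y_v$. Here $q$ is a nondegenerate quadratic form, whose index we call the \emph{tangential index} of $p$. We call $p$ \emph{saturated} if all $\varepsilon_v=-1$. Its index is then its tangential index plus its depth.

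\begin{theorem}
\label{exchange}
{\rm (The exchange theorem.)} Let $p$ be a critical point of index $\lambda$ with label set $\sigma$, and suppose $\varepsilon_v=+1$. Then $f$ can be changed in an arbitrarily small neighborhood of $p$, and not at all on $Z_v$, so that $\varepsilon_v$ becomes $-1$ and $p$ has index $\lambda+1$. Exactly one new critical point appears. It has index $\lambda$ and label set $\sigma-\{v\}$.
\end{theorem}

\begin{theorem}
\label{bordism}
Let $Q$ be a polyhedron of dimension $n\geq4$ with a $B$-structure, where $B$ is $O$, $SO$ or $Spin$. If $B=O$, assume that every facet is non-orientable. Suppose $[Q]$ is represented by a positive $L(Q)$-manifold. Then some positive polyhedron with a $B$-structure agrees with $Q$ near the boundary. If moreover $B=Spin$, $n\geq5$ and $Q$ is simply-connected, then $Q$ is positive.
\end{theorem}

\begin{theorem}
\label{obstruction}
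Let $Q$ be a polyhedron of dimension $n\geq4$ such that $U(Q)$ has a metric of positive scalar curvature, invariant or not.
\begin{enumerate}
\item The cycle $z(Q)$ bounds in $L(Q)$ over $\ZZ/2$, and over $\ZZ$ if $Q$ is oriented.
\item If $Q$ is spin, then $[Q]_{KO}=0$.
\end{enumerate}
\end{theorem}

\section{Existence of positive representatives.}
\label{representatives}

We first check that the class $[X]$ remembers the corners.

\begin{lemma}
\label{transversality}
If $[X^0]=[X^1]$ in $\Omega^B_n(C,\partial C)$, then there is an $L$-bordism with a $B$-structure from $X^0$ to $X^1$.
\end{lemma}

\begin{proof}
There is a compact $B$-manifold $Z^+$ with boundary $X^0\cup S\cup X^1$, and a map $(Z^+,S)\to(C,\partial C)$ which extends the two maps $\rho$. We may take it to be constant along collars of $X^0$ and $X^1$. Approximate it within $1/10$ by a smooth map $r:Z^+\to\RR^m$, unchanged near the $X^i$, such that $(\frac12,\dots,\frac12)$ is a regular value of $(r_v)_{v\in\sigma}$ for every $\sigma$.

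Put $Z=\{r_v\geq\frac12\text{ for all }v\}$ and $Z_v=Z\cap\{r_v=\frac12\}$. Then $Z$ misses $S$, and $Z_\sigma\neq\emptyset$ forces $\sigma\in L$. The ends of $Z$ are the manifolds $X^i$ with collars removed, which are copies of the $X^i$.
\end{proof}

Let $N$ be a closed manifold and $F:N\to\partial C$ a map. Call $(N,F)$ \emph{fibred} if one of the following holds.
\begin{enumerate}
\item[(a)] $N$ is a bundle whose fibre is a closed manifold of positive scalar curvature and whose structure group acts by isometries, and $F$ factors through the base.
\item[(b)] $(N,F)$ is zero in the Baas--Sullivan bordism theory \cite{ba} with singularities $P_1,\dots,P_k$, where the $P_i$ are closed manifolds with metrics $g_i$ of positive scalar curvature.
\end{enumerate}
Condition (b) means that $F$ extends over a compact $B$-manifold $Y$ with corners such that $\partial Y=N\sqcup(\partial_1Y\cup\dots\cup\partial_kY)$. There are mutually compatible splittings $\bigcap_{i\in I}\partial_iY=P_I\times Y(I)$, where $P_I=\prod_{i\in I}P_i$, and $F$ is constant along $P_I$.

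Stolz \cite{st}, Jung and F\"uhring \cite{f} obtain positive scalar curvature from these structures by shrinking fibres. The next lemma shows that this can be done together with cutting out corners.

\begin{lemma}
\label{fibred}
A class $\xi\in\widetilde\Omega^B_{n-1}(\partial C)$ with a fibred representative $(N,F)$ is represented by a positive $L$-manifold.
\end{lemma}

\begin{proof}
Define $r:N\times[0,1]\to C$ by first contracting $F$ linearly to $o$ and then following a fixed segment from $o$ to $\partial C$, with a smooth parametrization. The boundary of the class of $r$ is $\pm([N,F]-[N,\mathrm{const}])=\pm\xi$.

Now replace $F$ in this formula by a smooth map to $\RR^m$ within $1/10$ of it. By Sard's theorem there is $c\in\RR^m$ near $(\frac12,\dots,\frac12)$ such that $(c_v)_{v\in\sigma}$ is a regular value of $(r_v)_{v\in\sigma}$ for all $\sigma$. As in Lemma~\ref{transversality}, $X=\{r_v\geq c_v\text{ for all }v\}$ is an $L$-manifold. By excision its class is $\pm\xi$, and the sign is fixed by reversing the $B$-structure. Its double is
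\begin{equation}
\label{double}
U(X)=\{(x,s,y)\in N\times[0,1]\times\RR^m\mid y_v^2=r_v(x,s)-c_v\text{ for all }v\}.
\end{equation}

In case (a), choose the smooth approximation on the base. Then $U(X)$ is the pullback of the bundle to the closed $G$-manifold defined by (\ref{double}) from the base. Take an invariant metric on that manifold, pull back a connection, and shrink the fibres. This gives an invariant metric of positive scalar curvature.

In case (b), we first replace $(N,F)$ by a bordant pair. Choose collars of the $\partial_iY$ which miss $N$ and respect the splittings. Let $s_i$ be the collar coordinates, extended by $1$. Then
$$
\{s_i<1\text{ for }i\in I\}=P_I\times Y(I)\times[0,1)^I .
$$
On this set all $s_l$, and after a homotopy also $F$, are constant along $P_I$. Choose on it a smooth approximation $F_I$ of $F$ which is constant along $P_I$. Choose also a metric $g_I$ which is the product of the $g_i$, $i\in I$, with a metric on the remaining factors. Let $\theta_I$ be a smooth partition of unity, depending only on the $s_l$, subordinate to the sets
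$$
\{s_i<1\text{ for }i\in I,\ \ s_l>\tfrac12\text{ for }l\notin I\}.
$$
Replace $F$ by $\sum\theta_IF_I$ and give $Y$ the metric $\sum\theta_Ig_I$. Where $s_i<\frac12$ for all $i\in J$, only terms with $I\supset J$ contribute. There the metric splits off the factor $P_J$, and $F$ is constant along it.

Let $\chi$ be smooth with $\chi(0)=1$, $\chi'<0$ on $[0,\frac13)$ and $\chi=0$ on $[\frac13,1]$. Put $\varphi_i=\chi(s_i)$. The set $\{\sum\varphi_i\leq\frac12\}$ is a bordism from $N$ to the smooth closed hypersurface $\{\sum\varphi_i=\frac12\}$. Use this hypersurface as $N$ in (\ref{double}).

The metric induced on $U(X)$ is invariant. Near any point it is a Riemannian product $P_J\times U_0$, where $J=\{i\mid s_i<\frac12\}$. The $\varphi_i$ are functions on $U_0$, and they vanish nearby for $i\notin J$. Replacing each $g_i$ by $e^{-2t\varphi_i}g_i$ therefore gives a well-defined invariant metric. With $d_i=\dim P_i$, its scalar curvature is
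$$
\scal_{U_0}+\sum_{i\in J}e^{2t\varphi_i}\scal_{P_i}+2t\sum_id_i\Delta\varphi_i
-t^2\Big(\sum_id_i|\nabla\varphi_i|^2+\Big|\sum_id_i\nabla\varphi_i\Big|^2\Big).
$$
At every point some $\varphi_i$ is at least $1/2k$. By compactness the expression is at least $ae^{t/k}-b(1+t^2)$ with constants $a,b>0$. So it is positive for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
The classes of positive $L$-manifolds form a subgroup. So it suffices to see that each kernel is generated by classes with fibred representatives.

For $B=O$, we have $\Omega^O_*(L)\cong\Omega^O_*\otimes H_*(L;\ZZ/2)$. The kernel is generated by products of reduced classes with closed manifolds of positive dimension. The ring $\Omega^O_*$ is generated by even-dimensional real projective spaces and Dold manifolds, which have positive scalar curvature. Hence (a) applies.

For $B=U$, choose polynomial generators $P_i$ of $\Omega^U_*$ among the integral combinations of complex projective spaces and Milnor hypersurfaces. They have positive scalar curvature. Bordism with these singularities is integral homology \cite{ba}, so (b) applies.

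For $B=Spin$, let $\xi$ be in the kernel. By \cite[Theorem B]{st}, an odd multiple of $\xi$ satisfies (a) with fibre $\mathbb HP^2$. By \cite{ks}, the ring $\Omega^{Spin}_*[\frac12]$ is polynomial on the $K3$ surface and on manifolds $P_i$ of dimensions $8,12,\dots$ with positive scalar curvature. After inverting $2$, the map to bordism with these singularities has the same kernel as the map to $ko$ \cite[Section 3]{f}. So $2^l\xi$ satisfies (b) for some $l$. The class $\xi$ is an integral combination of these two multiples.
\end{proof}

\section{Exchange Theorems.}
\label{section-exchange}

The exchange already takes place in one variable.

\begin{example}
\label{example}
Let $\psi$ be a smooth compactly supported function on $[0,\infty)$ with $\psi(0)=0$ and $\psi'(0)=2$. Assume $\psi'=1$ at exactly one point, and $\psi''<0$ there. For $\delta>0$ the even function
$$
g_\delta(y)=y^2-\delta\psi(y^2/\delta)
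$$
equals $y^2$ outside a small interval, and $g_\delta'=2y(1-\psi'(y^2/\delta))$. The fixed minimum of $y^2$ has become a maximum, and one free orbit of minima has appeared. Passing back from $-g_\delta$ to $-y^2$ cancels a free orbit of index $1$ and raises the index of the fixed point. This is \cite[Example 4.1]{k} with the circle replaced by $\ZZ/2$.
\end{example}

\begin{proof}[Proof of Theorem \ref{exchange}]
Collect all coordinates in (\ref{chart}) other than $y_v$ into a vector $w$. Then $f=f(p)+\tilde q(w)+y_v^2$ with $\tilde q$ nondegenerate. Let $\beta(w)$ be a radial bump function with small support, equal to $1$ near $0$. Put
$$
f'=f(p)+\tilde q(w)+y_v^2-\delta\beta(w)\psi(y_v^2/\delta),
$$
and transport this change along the orbit. For small $\delta$ it is supported in the chart, and it vanishes where $y_v=0$.

On the support of $d\beta$ the norm of $d\tilde q$ is bounded below. So for small $\delta$ the derivative of $f'$ in $w$ vanishes only at $w=0$. Near $w=0$ we have $f'=f(p)+\tilde q(w)+g_\delta(y_v)$, and Example~\ref{example} gives the stated critical points.
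\end{proof}

We combine this with the equivariant surgery theorem of B\'erard Bergery and Hanke \cite[Theorem 2]{h}. It says that the existence of an invariant metric of positive scalar curvature is preserved by equivariant surgery of codimension at least $3$.

\begin{theorem}
\label{descent}
Let $Z$ be an $L$-bordism from $Q$ to a positive $L$-manifold $X$, let $f$ be a Morse function on $Z$, and let $0\leq j\leq3$. If $j<3$, assume that $f$ has no critical points of depth greater than $j$, and that those of depth $j$ have tangential index at least $3-j$.

Then $Z$ contains an $L$-bordism from $Q$ to a positive $L$-manifold which has a Morse function without critical points of depth $\geq j$.
\end{theorem}

\begin{proof}
Call a critical point \emph{deep} if its depth is at least $j$. Use Theorem~\ref{exchange} to saturate the deep points in order of decreasing depth. An exchange creates only a point of smaller depth, so the process stops. If $j=3$, every deep point now has index at least $3$. If $j<3$, no deep points were created and the tangential indices are unchanged, so the same is true.

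Next we move the deep points above all the others. Make the critical values of distinct orbits distinct, and choose an invariant gradient-like vector field which is standard in the charts (\ref{chart}). Its flow preserves the fixed set of every subgroup of $G$. Let $p$ be deep, with label set $\sigma$. Since $p$ is saturated, a trajectory ascending from it starts in $\{y_v=0,\ v\in\sigma\}$. It therefore stays over $Z_\sigma$ and cannot end at a point which is not deep. So whenever a deep point lies directly below one which is not deep, \cite[Theorem 4.1]{m} interchanges their levels without changing the vector field. The new function is invariant if the auxiliary cutoff function in that proof is chosen invariant.

After finitely many interchanges a regular value $c$ separates the deep points from the rest. An invariant smooth function on $U(Z)$ is a smooth function on $Z$, by Whitney's theorem on even functions. So $\{f\leq c\}$ is an $L$-bordism from $Q$ to an $L$-manifold $X'$ with $U(X')=f^{-1}(c)$.

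Descending through a critical orbit of index $\lambda$ changes the level set by an equivariant surgery of codimension $\lambda$. Thus $U(X')$ arises from $U(X)$ by surgeries of codimension at least $3$, and $X'$ is positive.
\end{proof}

\section{The Davis Complex and Obstructions.}
\label{obstructions}

Let $L=L(Q)$. Let $W$ be the right-angled Coxeter group with one generator for each facet of $Q$, where two generators commute if the facets meet. The Davis complex $\Sigma$ is obtained from $W\times C$ by gluing adjacent copies of $C$ along the sets $\{t_v=0\}$. Since $L$ is a clique complex, $\Sigma$ is a CAT(0) cube complex, on which $W$ acts properly and cocompactly \cite{d}. The kernel $\pi$ of $W\to G$ is torsion-free, so $\Sigma/\pi=B\pi$.

The same gluing applied to $W\times Q$ gives a connected manifold $M$ with $M/\pi=U(Q)$. It is orientable if $Q$ is. The map $\rho$ extends to an equivariant map $R:M\to\Sigma$. For any metric lifted from $U(Q)$, this map is a quasi-isometry.

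Part (1) of Theorem~\ref{obstruction} uses the following result, conjectured by Gromov.

\begin{theorem}[\cite{o}]
\label{width}
A complete connected manifold without boundary, of dimension $n\geq4$ and scalar curvature at least $1$, has a continuous map to a simplicial complex of dimension at most $n-2$ whose fibres have diameter at most a constant $D_n$.
\end{theorem}

The passage from such a map to the vanishing of a homology class is a standard argument about macroscopic dimension, due to Gromov and Dranishnikov \cite{dr}. We include it.

\begin{proof}[Proof of Theorem \ref{obstruction}]
(1) Rescale the metric so that Theorem~\ref{width} gives a map $\phi$ on $M$. Let $A\subset M$ be a compact smooth domain containing the chamber $Q$ in its interior. Each point of $\phi(A)$ has a neighborhood whose preimage in $A$ has diameter at most $D_n+2$. Since $\dim\phi(A)\leq n-2$, the domain $A$ has a finite open cover by sets of at most this diameter whose nerve $T$ has dimension at most $n-2$. Let $T_0\subset T$ be the nerve of the induced cover of $\partial A$. A partition of unity gives a map $\kappa:(A,\partial A)\to(T,T_0)$.

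Send each vertex of $T$ to the image under $R$ of a point of the corresponding open set. Extend this to $R':T\to\Sigma$ by geodesic coning, one simplex at a time. Balls in $\Sigma$ are convex. So there is a constant $D'$, independent of $A$, such that $R'\kappa$ is within $D'$ of $R$, and $R'(T_0)$ is within $D'$ of $R(\partial A)$.

Take $A$ so large that $R(\partial A)$ is farther than $D'$ from the apex $o$ of $C\subset\Sigma$. The geodesic homotopy from $R$ to $R'\kappa$ is then a homotopy of maps $(A,\partial A)\to(\Sigma,\Sigma-o)$. Since $H_n(T,T_0)=0$, we get $R_*[A,\partial A]=0$. On the other hand, $R^{-1}(o)$ lies in the interior of $Q$. So excision identifies this class with
$$
\rho_*[Q,\partial Q]\in H_n(C,\partial C)\cong H_n(\Sigma,\Sigma-o),
$$
which is the class of $z(Q)$. The argument works over $\ZZ/2$, and over $\ZZ$ if $Q$ is oriented.

(2) The equations defining $U(Q)$ show that its tangent bundle is stably the pullback of $TQ$. So it has a spin structure extending that of $Q$. By Rosenberg's theorem \cite{r}, positive scalar curvature implies that its class in $KO_n(B\pi)$ is killed by the assembly map. The group $\pi$ acts properly on a CAT(0) cube complex and so has the Haagerup property. Hence the assembly map is injective \cite{hk,bk}, and the class is zero. Collapsing everything outside the interior of one chamber gives a map $B\pi\to C/\partial C$, which takes this class to $[Q]_{KO}$.
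\end{proof}

\section{Proof of the main theorems.}

Call an $L$-bordism $Z$ from $Q$ to $X$ \emph{$j$-flat} if it has a Morse function $f$ without critical points of depth greater than $j$. The gradient flow then identifies a neighborhood of the points of depth greater than $j$ with a product over $[0,1]$. In particular, for $|\sigma|=j$ the set $Z_\sigma$ is a cobordism from $Q_\sigma$ to $X_\sigma$ which is a product near its side boundary.

\begin{lemma}
\label{step}
Let $Z$ be $j$-flat, where $j\leq2$, and let $X$ be positive. Suppose every $Z_\sigma$ with $|\sigma|=j$ is built from $Q_\sigma\times[0,1]$ by handles of index at least $3-j$. Then $Z$ contains a $(j-1)$-flat bordism from $Q$ to a positive $L$-manifold.
\end{lemma}

\begin{proof}
The handles give a Morse function $h_\sigma$ on $Z_\sigma$ which equals $f$ near $\partial Z_\sigma$. The supports of the differences $h_\sigma-f$ are disjoint compact subsets of the open faces. Interpolate between $f$ and $h_\sigma$ in small invariant tubular neighborhoods of these supports. This gives an invariant function which restricts to $h_\sigma$ on each $Z_\sigma$, and equals $f$ near the ends and near the deeper faces.

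Add small multiples of $y_v^2$, cut off near the critical points of $h_\sigma$, to make these points nondegenerate in $U(Z)$. The function is now Morse near all points of depth at least $j$. By \cite[Lemma 4.8]{wa} it can be made Morse by a perturbation away from them. Apply Theorem~\ref{descent}.
\end{proof}

We also need surgery in a face. Let $|\sigma|=j\geq1$, and let $S^k$ be a framed sphere in the interior of $Z_\sigma$. It has a neighborhood $S^k\times D_+^{n+1-k}$ in $Z$, where the subscript means that $j$ of the coordinates are nonnegative. Replace this by $D^{k+1}\times S_+^{n-k}$, with the same labels. The result is an $L$-bordism with the same ends, in which $Z_\sigma$ has undergone an ordinary surgery. The other faces of codimension at least $j$ are untouched, so $j$-flatness is preserved. If corners are ignored, we have attached a $(k+1)$-handle to $Z$. So for $k\leq1$ an orientation or spin structure extends, given a suitable framing.

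\begin{proof}[Proof of Theorem \ref{bordism}]
Lemma~\ref{transversality} gives a bordism $Z$ from $Q$ to a positive $L(Q)$-manifold $X$. We make it $j$-flat by descending induction on $j$. At each step we keep the names $Z$ and $X$.

\smallskip
\noindent{\bf Faces of codimension at least three.} Apply Theorem~\ref{descent} with $j=3$ to any Morse function. This makes $Z$ $2$-flat.

\smallskip
\noindent{\bf Faces of codimension two.} If $|\sigma|=2$ and $Z_\sigma\neq\emptyset$, then $\sigma$ is an edge of $L(Q)$. By the definition of the clique complex, $Q_\sigma\neq\emptyset$. Make $Z_\sigma$ connected by surgeries on pairs of points. It then has a handle decomposition on $Q_\sigma$ without $0$-handles \cite[Section 8]{m}. Lemma~\ref{step} makes $Z$ $1$-flat.

\smallskip
\noindent{\bf Facets.} In the same way make the $n$-manifold $Z_v$ connected, and choose a handle decomposition on $Q_v$ without $0$-handles. Since $Q_v$ is connected and of dimension at least $3$, the feet of the $1$-handles can be joined in pairs by disjoint arcs in $Q_v$. Each arc closes the core of its handle to a circle. We can assume that these circles preserve orientation. This is automatic for $B=SO$ or $Spin$, and for $B=O$ it can be arranged because $Q_v$ is non-orientable.

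A $1$-handle together with a neighborhood of its arc is then a boundary connected summand $S^1\times D^{n-1}$ of the union of $Q_v\times[0,1]$ and the $1$-handles. Do surgery on its core circle, with a framing for which the $B$-structure extends. Any framing is carried to the standard one by a diffeomorphism of $S^1\times D^{n-1}$. So the summand becomes $D^2\times S^{n-2}$, and the $1$-handle is replaced by an $(n-2)$-handle. Since $n\geq4$, all handles of $Z_v$ now have index at least $2$. Lemma~\ref{step} makes $Z$ $0$-flat.

Now $X$ agrees with $Q$ near the boundary. Interior connected sums make it connected, and they are equivariant surgeries of codimension $n$ on $U(X)$. This proves the first assertion.

\smallskip
\noindent{\bf The interior.} Assume $B=Spin$, $n\geq5$ and $\pi_1(Q)=1$. As in \cite{gl}, interior surgeries make $Z$ $2$-connected, so the pair $(Z,Q)$ is $2$-connected. An $r$-connected cobordism of dimension at least $r+4$ has a decomposition without handles of index at most $r$ \cite{w}. So Lemma~\ref{step} applies with $j=0$. It gives a bordism without critical points from $Q$ to a positive $L(Q)$-manifold. Hence $Q$ is positive.
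\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The condition depends only on the combinatorial type. It is necessary by Theorems~\ref{reflection} and~\ref{obstruction}(1).

Conversely, suppose it holds. To the interior of each facet attach a $1$-handle which makes that facet non-orientable. The combinatorial type does not change. Now apply Theorems~\ref{kernel} and~\ref{bordism} with $B=O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polytope}]
(1) Let $Q$ be an oriented polyhedron of the type of $P$. Then $z(Q)$ is a cycle on the dual sphere with all coefficients $\pm1$, so $z(Q)=\pm z(P)$. Necessity follows from Theorems~\ref{reflection} and~\ref{obstruction}(1).

For the converse, note that $P$ is parallelizable and so has a $U$-structure. By Theorem~\ref{kernel} its class has a positive representative. Retain only the orientations and apply Theorem~\ref{bordism} with $B=SO$.

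(2) The first statement follows from Theorems~\ref{kernel} and~\ref{bordism} with $B=Spin$. The second follows from Theorems~\ref{reflection} and~\ref{obstruction}(2).

(3) The hypothesis says that $\dim L(P)\leq n+3$. The homotopy groups of the cofibre $KO/ko$ lie in degrees at most $-4$. So the Atiyah--Hirzebruch spectral sequence gives $(KO/ko)_n(L(P))=0$. Hence $ko_{n-1}(L(P))\to KO_{n-1}(L(P))$ is injective, and (3) follows from (2).
\end{proof}

\begin{remark}
Every small cover of $P$ is a quotient of $U(P)$ by a freely acting subgroup of $G$. So for $n\geq5$ all small covers of $P$ have positive scalar curvature if $[P]_{ko}=0$, and none has if $[P]_{KO}\neq0$.
\end{remark}

\begin{remark}
Theorems~\ref{main} and~\ref{polytope}(1) settle the question of combinatorial types. The finer question of whether the polytope $P$ itself is positive is not completely settled here. In dimension $4$ the interior step of the proof of Theorem~\ref{bordism} fails. In higher dimensions we have not decided the case $[P]_{ko}\neq0$, $[P]_{KO}=0$, which requires $n+5$ pairwise intersecting facets.

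Both difficulties disappear after stabilization. Let $J$ be a closed simply-connected spin $8$-manifold with $\hat A(J)=1$. Periodic $K$-homology is obtained from connective $K$-homology by inverting the class of $J$. So Theorems~\ref{kernel}, \ref{bordism} and~\ref{obstruction}(2) show that $P\times J^l$ is positive for some $l$ if and only if $[P]_{KO}=0$.
\end{remark}

\end{document}
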